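\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Random Perturbations of 2-dimensional Hamiltonian Flows\\ with Arbitrary Critical Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A particle is carried by a planar flow with a smooth periodic stream function
and is subject to molecular diffusion of strength $\eps$. We study its effective
diffusivity $D(\eps)$ as $\eps\to0$, with no assumption on the critical points.
For every cellular flow $D(\eps)/\sqrt\eps$ converges. We identify the limit and
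the directions in which it vanishes. In a given direction the effective
diffusivity is $\eps^{m/(m+1)+o(1)}$, where $m$ is a minimax of the order of
vanishing of the stream function. For analytic flows the order of magnitude is
exactly $\eps^{m/(m+1)}$. For smooth flows this can fail, for each $m\ge2$.
\end{abstract}

\section{Introduction}\label{se1}

Let $H$ be a $C^\infty$ function on $\T^2=\R^2/\Z^2$, let
$v=\nabla^\perp H=(-\partial_2H,\partial_1H)$, and let
\[
dX^\eps_t=v(X^\eps_t)\,dt+\sqrt\eps\,dW_t,\qquad X^\eps_t\in\R^2 .
\]
On large scales $X^\eps_t$ behaves as a Brownian motion. Its covariance matrix
\[
D(\eps)=\lim_{t\to\infty}t^{-1}\,\mathbf E\,X^\eps_t\otimes X^\eps_t
\]
is called the effective diffusivity.

The behavior of $D(\eps)$ as $\eps\to0$ depends first of all on the topology of
the stream lines. We say that the flow has \emph{open channels} if the level set
of some regular value of $H$ has a component that is not contractible in $\T^2$.
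All other flows are called \emph{cellular}. This includes every flow for which
some level set cuts the plane into bounded pieces. For a cellular flow we add a
constant to $H$ so that all loops in $\{H\neq0\}$ are contractible
(Lemma~\ref{level}).

For particular cellular flows, the law
\begin{equation}\label{sqrt}
D(\eps)=(d+o(1))\sqrt\eps
\end{equation}
was found by boundary layer arguments in \cite{Ch,RBDH,Sh,So}. Fannjiang and
Papanicolaou \cite{FP} treated symmetric rectangular cells by a variational
method, and Heinze \cite{He} obtained bounds for rectangular cells. Koralov
\cite[Theorem 1.1]{Ko} proved (\ref{sqrt}) for all smooth cellular flows with
nondegenerate critical points. Later, Novikov, Papanicolaou and Ryzhik \cite{NPR}
developed an analytic theory of the boundary layer on the graph of separatrices.
Intermediate time scales were described in \cite{HKP,HIKNP}, again for
nondegenerate critical points. For arbitrary periodic flows, Zlato\v s \cite{Zl}
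determined $\lim\eps D(\eps)$, but in the cellular case this limit is zero.

We remove the assumption on the critical points altogether. There may thus be
infinitely many cells, whole curves of stagnation points, and an irregular set
on which $H$ is flat. Let $\ord(x)\in\{0,1,\dots,\infty\}$ be the order of
vanishing of $H$ at $x$. Let $[\gamma]\in\Z^2$ be the homology class of a loop
$\gamma$ in $\T^2$. For $e\in\R^2\setminus\{0\}$ put
\[
m(e)=\min_{\gamma:\ e\cdot[\gamma]\ne0}\ \sup_{x\in\gamma}\ \ord(x).
\]
For a cellular flow $m(e)\ge1$.

\begin{theorem}\label{t1}
For every smooth cellular flow there is a matrix $d$ such that (\ref{sqrt})
holds. It is given by formula (\ref{formula}) below, and $e\cdot de>0$ if and
only if $m(e)=1$.
\end{theorem}

For instance, $d$ is positive definite if the zero level contains finitely many
critical points, however degenerate. The next theorem gives the rate in the
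directions where $d$ vanishes.

\begin{theorem}\label{t2}
Consider a smooth cellular flow. Let $e\ne0$ and $m=m(e)$. As $\eps\to0$:

(a) If $m<\infty$, then
$\eps^{\frac m{m+1}+o(1)}\le e\cdot D(\eps)e\le C\eps^{\frac m{m+1}}$.

(b) If $m=\infty$, then $e\cdot D(\eps)e=\eps^{1+o(1)}$.

(c) If $H$ is real analytic and not constant, then $m<\infty$ and
$e\cdot D(\eps)e\asymp\eps^{\frac m{m+1}}$.
\end{theorem}

The exponent is the one suggested by the classical scaling of a boundary layer
on a single wall $H=x_2^m$ (L\'ev\^eque's scaling when $m=2$). One might expect
that $\eps^{-m/(m+1)}e\cdot D(\eps)e$ always has a positive limit, as it does for
$m=1$. This is false.

\begin{theorem}\label{t3}
For each integer $m\ge2$ there are a smooth cellular flow and a vector $e$ with
$m(e)=m$ and $\liminf_{\eps\to0}\eps^{-\frac m{m+1}}\,e\cdot D(\eps)e=0$.
\end{theorem}

We do not decide whether the limit exists for analytic $H$ when $m\geq2$.

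The proofs use the cell problem, whose solution may be thought of as a
temperature. We write the effective diffusivity as the heat flux through the
set $\{\ord\ge m\}$, and estimate this flux by induction on the order of
vanishing. For $m=1$ we find that the critical set carries a negligible part of
the flux. This allows us to pass to a limit problem on the regular part of the
zero level. The lower bound uses the fact that the temperature and the stream
function of the heat flux are global coordinates on the plane.

\medskip\noindent{\bf Remark.} With open channels, $e\cdot D(\eps)e$ is of order
$\eps$ across the channels and of order $1/\eps$ in all other directions. This
is essentially known \cite{BGW,AM,FP,Ko,Zl}, and we recall the argument. So for
\emph{every} smooth periodic $H$ and every $e\ne0$ the following limit exists:
\[
\lim_{\eps\to0}\frac{\ln(e\cdot D(\eps)e)}{\ln\eps}\in
\Big\{-1,\ \frac12,\ \frac23,\ \frac34,\ \dots\Big\}\cup\{1\}.
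\]
Shear flows and the functions $H=(\sin2\pi x_1\sin2\pi x_2)^m$ realize all these
values.

\medskip
Section~\ref{se2} introduces the fluxes, and Section~\ref{se3} estimates them.
Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{se4} and \ref{se5}.
Section~\ref{se6} treats open channels and proves Theorem~\ref{t3}. The proofs of
four geometric lemmas are postponed to Section~\ref{se7}.

\section{Construction of the Fluxes}\label{se2}

Put
\[
\kappa=\eps/2,\qquad \eta=\kappa^{m/(m+1)},\qquad Z_m=\{x:\ord(x)\ge m\}.
\]
Positive constants $c,C$ never depend on $\kappa$. A function $\phi$ on a
periodic subset of $\R^2$ is called \emph{$e$-periodic} if
$\phi(x+\bk)=\phi(x)+e\cdot\bk$ for $\bk\in\Z^2$. Let $u$ be the $e$-periodic
solution, unique up to a constant, of the cell problem
\begin{equation}\label{cell}
\kappa\Delta u+v\cdot\nabla u=0 .
\end{equation}
The equation says that $J=\kappa\nabla u-H\nabla^\perp u$ is divergence free. Let
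\[
E(S)=\kappa\int_S|\nabla u|^2,\qquad \sigma=\sigma(e)=E(\T^2)\ge\kappa|e|^2 .
\]
Since $u(X^\eps_t)$ is a martingale, we have the usual formula
$e\cdot D(\eps)e=2\sigma$. Also
\begin{equation}\label{fluxid}
\sigma=\int_{\T^2}J\cdot\nabla\phi\qquad\text{for every Lipschitz $e$-periodic }\phi .
\end{equation}

Until Section~\ref{se6} the flow is cellular. The next two lemmas are proved in
Section~\ref{se7}.

\begin{lemma}\label{level}
After adding a uniquely determined constant to $H$, all loops in $\{H\ne0\}$ are
contractible. Let $t>0$ and $-t$ be regular values, and remove from $\T^2$ the
closed discs bounded by the curves $|H|=t$. The remaining set lies in
$\{|H|<t\}$ and contains loops of every class.
\end{lemma}

\begin{lemma}\label{jumps}
Let $m$ be an integer, $1\le m\le m(e)$. There is a locally constant
$e$-periodic function $f$ on $\R^2\setminus Z_m$ such that $|f(x)-f(x')|\le Cn$
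whenever $x$ and $x'$ are joined by a polygonal path that meets $Z_m$ only $n$
times.
\end{lemma}

If $f$ is bounded and defined almost everywhere near the support of
$\zeta\in C^1_c$, put
\[
T(\zeta)=-\int f\,J\cdot\nabla\zeta .
\]
This is the flux of $J$ through the jumps of $f$, with weight $\zeta$. It does
not change if a constant is added to $f$. Equation (\ref{cell}) and the
quantities $T$ and $E$ are invariant under rotations and dilations. Dividing
both $H$ and $\kappa$ by $A$ preserves (\ref{cell}) and divides $T$ and $E$ by $A$.

We need two local estimates. First, suppose that $\osc f\le C$, and that
$|H|\le C\kappa$ on a set $S$ outside which $\zeta=0$. Then
$|J|\le C\kappa|\nabla u|$ on $S$, so
\begin{equation}\label{triv}
|T(\zeta)|\le C\|\nabla\zeta\|_\infty\big(\kappa|S|E(S)\big)^{1/2}.
\end{equation}
The second estimate concerns a single wall.

\begin{lemma}\label{wall}
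Let $u$ solve (\ref{cell}) in an open subset $Q$ of the unit disc. Let
$\kappa\le1$ and $\delta=\kappa^{1/(m+1)}$. Suppose that $y\in C^1(Q)$ and
$H_0=\pm y^m$ satisfy
\[
|\nabla y|\le L,\qquad |\{|y|\le\delta\}|\le L\delta,\qquad |H-H_0|\le L\kappa .
\]
Suppose that $\osc f\le L$ and that $f$ is constant on each of the sets
$\{y>\delta\}$ and $\{y<-\delta\}$. Then
$|T(\zeta)|\le C(m,L)\|\nabla\zeta\|_\infty(\eta E(Q))^{1/2}$ for
$\zeta\in C^1_c(Q)$.
\end{lemma}

\begin{proof}
Let $f_\pm$ be the two constants. Fix a smooth function $\beta$, equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\int s^m\beta'(s)\,ds=0$. Put
\[
\phi(y)=f_-+(f_+-f_-)\beta(y/\delta),\qquad
\psi(y)=\pm\int_{-\delta}^ys^m\phi'(s)\,ds .
\]
Then $\nabla\psi=H_0\nabla\phi$ and $|\psi|\le C\delta^m$. Both $\psi$ and
$\phi-f$ vanish for $|y|>\delta$. Since $J$ and $\nabla^\perp u$ are divergence
free,
\[
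T(\zeta)=\int(\phi-f)J\cdot\nabla\zeta
+\int\zeta\big(\kappa\nabla u-(H-H_0)\nabla^\perp u\big)\cdot\nabla\phi
+\int\psi\,\nabla^\perp u\cdot\nabla\zeta .
\]
Each integrand is supported in $\{|y|\le\delta\}$ and is bounded by
$C\delta^m\|\nabla\zeta\|_\infty|\nabla u|$. Apply the Cauchy--Schwarz inequality
and note that $\delta^{2m+1}/\kappa=\eta$.
\end{proof}

\section{The Upper Bound on the Fluxes}\label{se3}

We say that a disc has \emph{order $k$ and amplitude $A$}, with constant $L$, if
after rescaling it to the unit disc and dividing $H$ by $A$ we have
\[
\|H\|_{C^{k+1}}\le L,\qquad|\nabla^kH(0)|\ge1/L .
\]
We lower the order by means of a Whitney cover adapted to $H$, in the spirit of
\cite{FePh}. Suppose that $\|H\|_{C^k}\le L$, and put
\[
r(x)=\sum_{i<k}|\nabla^iH(x)|^{1/(k-i)} .
\]
Then $\{r=0\}=Z_k$, and Taylor's formula gives
\begin{equation}\label{slow}
r(x')\le C\big(r(x)+|x-x'|\big).
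\end{equation}
Hence, for small $c_*$, we have $r\asymp r(x)$ on the disc $B(x,c_*r(x))$. This
disc has order less than $k$ and amplitude $r(x)^k$, with a constant that
depends only on $k,L,c_*$.

Given $\rho'>0$, the usual maximal packing argument gives discs
$B_j=B(x_j,c_*r_j)$, $r_j=r(x_j)$, with bounded overlap. It also gives a smooth
partition of unity $\zeta_j\geq0$ on $\{r>0\}$ with
$\supp\zeta_j\subset\rho'B_j$ and $|\nabla\zeta_j|\le C/r_j$. We call this the
\emph{$k$-cover}. It does not depend on $\kappa$. The function
$\zeta_*=1-\sum_{r_j^k\ge\kappa}\zeta_j$ satisfies
\begin{equation}\label{star}
|\nabla\zeta_*|\le C\kappa^{-1/k},\qquad
\{\zeta_*\ne0\}\subset\{r\le C\kappa^{1/k}\}\subset\{|H|\le C'\kappa\}.
\end{equation}

\begin{lemma}\label{local}
Given $m,k,L$, there are $\rho,C>0$ with the following property. Let $B$ be a
disc of radius $R$, order $k$ and amplitude $A\ge\kappa$, with constant $L$. Let
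$f$ be locally constant on $B\setminus Z_m$, with $\osc f\le L$. Then
\[
|T(\zeta)|\le CR\|\nabla\zeta\|_\infty\big(\eta A^{1/(m+1)}E(B)\big)^{1/2},
\qquad\zeta\in C^1_c(\rho B).
\]
\end{lemma}

\begin{proof}
By scaling we may assume that $R=A=\|\nabla\zeta\|_\infty=1$. After a rotation,
$|\partial_2^kH|\ge c$ on a square $Q$ of fixed size around the center. In
particular $Z_1\cap Q$ has measure zero. We take $\rho$ small compared with $Q$.
If $k<m$, then $f$ is constant on $Q$ and $T(\zeta)=0$.

Let $k=m$. We may assume that $Z_m$ meets $\rho B$. There is then a rectangle
$Q'$, $\rho B\subset Q'\subset Q$, in which $\{\partial_2^{m-1}H=0\}$ is a graph
$x_2=b(x_1)$ of bounded slope joining the vertical sides. This graph contains
$Z_m\cap Q'$. If the inclusion is strict, then $Q'\setminus Z_m$ is connected
and $T(\zeta)=0$. Otherwise Taylor's formula gives $H=(x_2-b(x_1))^mG$ with
$|G|\ge c$ and $\|G\|_{C^1}\le C$. Then Lemma~\ref{wall} applies with
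$y=(x_2-b)|G|^{1/m}$.

Let $k>m$, and assume the lemma for lower orders. Take the $k$-cover, with
$\rho'$ given by the induction hypothesis. Only the discs that meet both
$\rho B$ and $Z_1$ contribute to $T(\zeta)$. We claim that, if $c_*$ is small,
these discs satisfy
\begin{equation}\label{radii}
\sum r_j\le C .
\end{equation}
Consider a vertical segment crossing $Q$. Let $x$ be a point of it where $r$ is
smallest, and let $x'$ be another point of it, at distance $s\ge C_1r(x)$. For
large $C_1$, Taylor's formula along the segment and (\ref{slow}) give
$|H(x')|\ge cs^k\ge c'r(x')^k$. On the other hand, $|H|\le Cc_*r^k$ on every
$B_j$ that meets $Z_1$. So for small $c_*$ such discs meet the segment only
within distance $C_1r(x)$ of $x$, where $r\asymp r(x)$. By bounded overlap, the
segment meets a bounded number of them. Integration in $x_1$ gives
(\ref{radii}).

The induction hypothesis and the Cauchy--Schwarz inequality now yield
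\begin{equation}\label{sum}
\sum_{r_j^k\ge\kappa}|T(\zeta\zeta_j)|\le
C\Big(\eta E(B)\sum r_j^{k/(m+1)}\Big)^{1/2}\le C(\eta E(B))^{1/2}.
\end{equation}
Since $r\ge|\partial_2^{k-1}H|$, the vertical sections of
$Q\cap\{r\le C\kappa^{1/k}\}$ have diameter $O(\kappa^{1/k})$. By (\ref{triv})
and (\ref{star}),
\begin{equation}\label{rem}
|T(\zeta\zeta_*)|\le C\big(\kappa^{1-1/k}E(B)\big)^{1/2}\le C(\eta E(B))^{1/2}.
\end{equation}
Adding (\ref{sum}) and (\ref{rem}) completes the induction.
\end{proof}

\begin{lemma}\label{upper}
If $m$ is an integer and $1\le m\le m(e)$, then $\sigma\le C\eta$.
\end{lemma}

\begin{proof}
Take $f$ from Lemma~\ref{jumps}, and take the $N$-cover of $\T^2$ with $N=6m+7$.
For small $c_*$ and each $j$ there are $k<N$ and two orthogonal directions such
that the $k$-th derivatives of $H$ in these directions do not vanish on $2B_j$.
Any two points of $B_j$ are therefore joined by two segments that contain at
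most $2N$ zeros of $H$. Thus $\osc_{B_j}f\le C$. By bounded overlap
$\sum r_j^2\le C$, so Lemma~\ref{local} gives
\begin{equation}\label{sumtop}
\sum_{r_j^N\ge\kappa}|T(\zeta_j)|\le
C\Big(\eta\sigma\sum r_j^{N/(m+1)}\Big)^{1/2}\le C(\eta\sigma)^{1/2}.
\end{equation}

The function $\varphi=f-e\cdot x$ is periodic, and
$T(\zeta_j)=\int\zeta_jJ\cdot e-\int\varphi J\cdot\nabla\zeta_j$. There are at
most $C\kappa^{-2/N}$ discs with $r_j^N\ge\kappa$. Subtract a constant from
$\varphi$ on each component of their union, so that $|\varphi|\le C\kappa^{-2/N}$
there. This does not affect the formula for $T(\zeta_j)$. By (\ref{fluxid}) and
(\ref{star}),
\begin{equation}\label{remtop}
\Big|\sigma-\sum_{r_j^N\ge\kappa}T(\zeta_j)\Big|
=\Big|\int\zeta_*J\cdot e-\int\varphi J\cdot\nabla\zeta_*\Big|
\le C(\kappa^{1-6/N}\sigma)^{1/2}=o\big((\eta\sigma)^{1/2}\big).
\end{equation}
Hence $\sigma\le C(\eta\sigma)^{1/2}$.
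\end{proof}

For $m=1$ we need to know that almost all of the flux passes through regular
points. Let $\Sigma=Z_1\setminus Z_2$. This is a one-dimensional manifold. We
orient it by $v$ and give it the length element $d\theta=|\nabla H|\,dl$.

\begin{lemma}\label{tight}
Let $m=1$. There are countably many smooth functions $\xi_\nu\ge0$, independent
of $\kappa$ and supported in discs without critical points, such that:

(a) $\sum\xi_\nu=1$ on $\Sigma$. The restriction of $\xi_\nu$ to $\Sigma$ has
variation at most $C$ and is supported on an arc of $\theta$-length at most
$CA_\nu$, where $\sum A_\nu^{1/2}<\infty$.

(b) For some sequence of finite partial sums $\psi_n$ that exhausts the series
$\sum\xi_\nu$,
\[
\lim_{n\to\infty}\limsup_{\kappa\to0}\kappa^{-1/2}|\sigma-T(\psi_n)|=0 .
\]
Here $T$ is applied term by term.
\end{lemma}

\begin{proof}
Start with the $N$-cover of the torus. Replace each disc of order $k\ge2$ by its
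$k$-cover, multiply the partitions of unity, discard the discs that miss $Z_1$,
and repeat. After at most $N$ steps only discs of order one contribute. Let
$\xi_\nu$ be the resulting products, and let $A_\nu$ be the amplitudes. By
(\ref{radii}), each step multiplies $\sum A^{1/2}$ by a bounded factor. In a disc
of order one, $\Sigma\cap\supp\xi_\nu$ lies on a single graph of bounded slope.
This gives (a).

For (b), we show that each replacement can be truncated to finitely many terms.
That is, in the normalization used for Lemma~\ref{local},
\begin{equation}\label{trunc}
\lim_{\tau\to0}\limsup_{\kappa\to0}\kappa^{-1/2}
\Big|T(\zeta)-\sum_{r_j\ge\tau}T(\zeta\zeta_j)\Big|=0 .
\end{equation}
Recall that $E\le C\sqrt\kappa$ by Lemma~\ref{upper}. For $k\ge3$, (\ref{trunc})
follows from the first inequalities in (\ref{sum}) and (\ref{rem}), with
(\ref{sum}) restricted to $r_j<\tau$. The corresponding statement for $\sigma$
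and the cover of the torus follows in the same way from (\ref{sumtop}) and
(\ref{remtop}).

Let $k=2$. Let $Z'$ be the set of points of $Z_2\cap\supp\zeta$ at which the
Hessian is degenerate. It lies on the curve $\partial_2H=0$. The remaining points
of $Z_2\cap\supp\zeta$ are isolated, so there are countably many of them. Put
$\ell=\kappa^{1/3}$. Choose a cutoff $\chi$, equal to one within distance $\ell$
of $Z'$, that is a sum of $O(1/\ell)$ functions with gradients $O(1/\ell)$. We
take these functions to be supported in discs of radius $C\ell$, centered on
$Z'$, with bounded overlap.

In each of these discs $H=\pm y^2+O(\kappa)$, where $y$ is affine and
$|\nabla y|\asymp1$. Rescale the disc to unit size and divide $H$ by $\ell^2$.
The diffusivity becomes $\kappa'=\kappa/\ell^2\to0$, and the zeros of $H$ lie in
$\{|y|\le C\kappa'^{1/2}\}\subset\{|y|\le\kappa'^{1/3}\}$. So Lemma~\ref{wall}
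applies with $m=2$. Summing over the discs, we get
\[
|T(\zeta\chi)|\le C\big(\ell^{-1}\kappa^{2/3}\ell^{2/3}E\big)^{1/2}
=C(\kappa^{5/9}E)^{1/2}=o(\sqrt\kappa).
\]
On $\supp\chi$ we have $r\le C\ell$. Therefore the terms
$T(\zeta(1-\chi)\zeta_j)$ still obey (\ref{sum}). They equal $T(\zeta\zeta_j)$
when $r_j\ge\tau$ and $\kappa$ is small.

Finally, $\zeta(1-\chi)\zeta_*$ vanishes outside
$S=(\supp\zeta\cap\{r\le C\sqrt\kappa\})\setminus\{\chi=1\}$. The vertical
sections of $\supp\zeta\cap\{r\le C\sqrt\kappa\}$ have diameter
$O(\sqrt\kappa)=o(\ell)$. So $S$ misses every vertical line through $Z'$. As
$\kappa\downarrow0$, the projections of the compact sets
$\supp\zeta\cap\{r\le C\sqrt\kappa\}$ to the $x_1$-axis decrease to the
projection of $Z_2\cap\supp\zeta$. This differs from the projection of $Z'$ by a
countable set. Hence $|S|=o(\sqrt\kappa)$, and (\ref{triv}) gives
$|T(\zeta(1-\chi)\zeta_*)|\le C(|S|E)^{1/2}=o(\sqrt\kappa)$. This proves
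(\ref{trunc}).
\end{proof}

\section{The Limit of the Boundary Layer}\label{se4}

In this section $m=1$, and $\Sigma$ is regarded as a periodic subset of $\R^2$.
For $p\in\Sigma$ and small $|t|$, let $p(t)$ be the point with $H=t$ on a short
transversal through $p$.

Let $\Omega$ be a component of $\{H>0\}$ in the plane. By Lemma~\ref{level} it
projects injectively to $\T^2$, so the sets $\Omega\cap\{H\ge t\}$, $t>0$, are
compact. Fix a point of $\Omega$, and let $\Omega_t$ be the component of
$\{H>t\}$ containing it. These domains increase to $\Omega$ as $t\downarrow0$.
The following lemma is proved in Section~\ref{se7}.

\begin{lemma}\label{contours}
Let $p_1,\dots,p_n\in\Sigma$. The partition of the points $p_i(t)$ into closed
stream lines, and their cyclic order on each line, are the same for all
sufficiently small regular values $t>0$. Two of them lie on one stream line if
and only if $p_i$ and $p_j$ border the same $\Omega$ and lie in the same
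component of $\R^2\setminus\Omega_t$.
\end{lemma}

Thus $\Sigma$ splits into cyclically ordered classes, which we call
\emph{positive contours}. The values $t<0$ define the \emph{negative contours}.
A contour $\Gamma$ is a union of components of $\Sigma$, no two of which are
translates of each other. Its $\theta$-length $|\Gamma|$ is finite by
Lemma~\ref{tight}(a). Measuring length from a base point, we identify $\Gamma$
with an open subset of full measure of the circle $\R/|\Gamma|\Z$.

For real functions on this circle, write $g=\sum\hat g(\omega)e^{i\omega\theta}$
with $\omega\in2\pi\Z/|\Gamma|$, and put
\[
\cE_\Gamma(g,\phi)=|\Gamma|\sum_\omega\sqrt{-i\omega}\;\hat g(\omega)
\overline{\hat\phi(\omega)},\qquad\operatorname{Re}\sqrt{-i\omega}\ge0 .
\]
Then
\begin{equation}\label{gagl}
\cE_\Gamma(g,g)=\frac1{4\sqrt\pi}\int_\Gamma\int_0^\infty
\frac{|g(\theta+s)-g(\theta)|^2}{s^{3/2}}\,ds\,d\theta .
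\end{equation}
For periodic or $e$-periodic functions on $\Sigma$, let $\cE_+$ and $\cE_-$ be
the sums of $\cE_\Gamma$ over the positive and the negative contours, taken
modulo translations. Let $\cE=\cE_++\cE_-$ and $\|g\|^2=\cE(g,g)$. Each of
$|\cE_\pm(g,\phi)|$ and $|\cE(g,\phi)|$ is at most $\sqrt2\,\|g\|\|\phi\|$.

The limit problem is to find an $e$-periodic $g$ on $\Sigma$ with
$\|g\|<\infty$ such that
\begin{equation}\label{limit}
\cE(g,\phi)=0\qquad\text{for all periodic $\phi$ with }\|\phi\|<\infty .
\end{equation}
This is a form of the Childress problem \cite{Ch,NPR} that does not require a
graph of separatrices. The difference $\phi$ of two solutions has $\|\phi\|=0$,
so $\cE(g,g)$ is the same for all solutions. We shall show that a solution
exists and that
\begin{equation}\label{formula}
e\cdot de=\sqrt2\;\cE(g,g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $e\cdot D(\eps)e=2\sigma$ and $\eps=2\kappa$, we obtain (\ref{sqrt}) and
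(\ref{formula}) once we show the following. Every sequence $\kappa\to0$ has a
subsequence along which $\kappa^{-1/2}\sigma\to\cE(g,g)$ for some solution $g$
of (\ref{limit}).

\emph{Step 1. Compactness.} We use the boundary layer coordinates of
\cite{Ch,Ko}. Near each component $I$ of $\Sigma$, extend $\theta$ so that
$\nabla\theta\perp\nabla H$. Put $h=H/\sqrt\kappa$ and
$\mu=|\nabla H|/|\nabla\theta|$. For small $\kappa$ the coordinates $(\theta,h)$
cover any given compact subset of $I\times\R$, and $\mu\to1$ there. We have
\begin{equation}\label{bl}
(\mu u_h)_h+\kappa(\mu^{-1}u_\theta)_\theta+u_\theta=0,\qquad
\kappa|\nabla u|^2dx=\sqrt\kappa\,(\mu u_h^2+\kappa\mu^{-1}u_\theta^2)\,d\theta\,dh .
\end{equation}
Since $\sigma\le C\sqrt\kappa$, the functions $u_h$ and $\sqrt\kappa\,u_\theta$
are bounded in $L^2_{\rm loc}$. Along a subsequence, $u_h$ converges weakly to
some $G\in L^2((\Sigma/\Z^2)\times\R)$. For $\phi\in C_c^\infty(\R)$, the equation
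shows that $\int(u+\kappa\mu^{-1}u_\theta)\phi(h)\,dh$ has a $\theta$-derivative
bounded in $L^2_{\rm loc}$. Hence there are constants $c_I=c_I(\kappa)$ such that
$u-c_I$ is bounded in $L^2_{\rm loc}(I\times\R)$.

\emph{Step 2. Passing the critical set.} We first note that
\begin{equation}\label{noweight}
\lim_{\tau\to0}\ \sup_{t>0}\ \frac1t\int_{\{|H|<t,\ |\nabla H|<\tau\}}|\nabla H|^2=0,
\end{equation}
the integral being over a subset of the torus. Indeed, let
$V=\beta(|\nabla H|/\tau)\nabla H$, where $\beta\ge0$ is a cutoff equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$. Integrate $V$ against the gradient of the
truncation of $H/t$ to $[-1,1]$. The supremum in (\ref{noweight}) is then at most
$\int|\operatorname{div}V|\le C\int_{\{|\nabla H|\le2\tau\}}|\nabla^2H|$. This
tends to zero, because $\nabla^2H=0$ almost everywhere on $\{\nabla H=0\}$.

Let $p\ne p'$ lie on a positive contour $\Gamma$ that borders $\Omega$. Join them
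by a simple arc in $\Omega$ that follows the lines $\theta={\rm const}$ near its
ends. For small regular $s$, the part of the arc in $\Omega_s$ has both ends on
one boundary curve. So the arc divides $\Omega_s$, and hence $\Omega$, into two
parts. The points of $\Gamma$ that border one of these parts are exactly those
between $p$ and $p'$.

Let $\chi$ be the indicator of that part, modified near $p$ and $p'$ so as to be
a smooth function of $\theta$ there. Fix a small regular $s$, and multiply
$\chi$ by the indicator of the component of $\R^2\setminus\Omega_s$ that contains
$\Gamma$. For $\phi\in C_c^\infty(0,\infty)$ and small $\kappa$, the function
$\chi\phi(H/\sqrt\kappa)$ is smooth and has compact support in $\Omega$. Testing
(\ref{cell}) with it gives
\[
\iint u\,\phi\,\chi_\theta\,dh\,d\theta
=-\int\chi\phi'\,\nabla u\cdot\nabla H\,dx
-\sqrt\kappa\int\phi\,\nabla u\cdot\nabla\chi\,dx .
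\]
The last term is $O(\sqrt\kappa)$. In the preceding term, the contribution of
$\{|\nabla H|<\tau\}$ tends to zero with $\tau$, uniformly in $\kappa$. This
follows from (\ref{noweight}), the bound $\sigma\le C\sqrt\kappa$ and the
Cauchy--Schwarz inequality. In the remaining region we use Step~1. The left side
does not depend on $s$. Letting $\kappa\to0$ and then $s\to0$, we obtain by
Lemma~\ref{contours}
\begin{equation}\label{transport}
\lim_{\kappa\to0}\iint u\,\phi\,\chi_\theta\,dh\,d\theta
=-\int_\Gamma\int_0^\infty\chi\,G\phi'\,dh\,d\theta .
\end{equation}
Negative contours are treated in the same way.

\emph{Step 3. The limit equation.} Take $\int\phi=1$ in (\ref{transport}). It
follows that $c_I-c_{I'}$ is bounded if $I$ and $I'$ lie on one contour. It is
also bounded if $I'$ is a translate of $I$. We may therefore use a single
constant on each class of the equivalence relation generated by these two
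relations. Along a further subsequence, $u-c_I$ converges weakly to an
$e$-periodic function $U$ on $\Sigma\times\R$, with $U_h=G$ and
$U_{hh}+U_\theta=0$. In particular $U$ is smooth. Put $g=U(\cdot,0)$.

Let the modification of $\chi$ in (\ref{transport}) shrink to the points $p,p'$.
We get
\[
\int\big(U(p',h)-U(p,h)\big)\phi\,dh=\int_p^{p'}\!\!\int G\phi'\,dh\,d\theta .
\]
So $\int U\phi\,dh$ extends to an absolutely continuous function on the whole
circle. Consequently $U$ is a locally square integrable solution of
$U_{hh}+U_\theta=0$ on the whole half-cylinder over $\Gamma$. Since $U_h\in L^2$,
its Fourier coefficients are $\hat g(\omega)\exp(-\sqrt{-i\omega}\,|h|)$. It
follows that $\|g\|^2=\iint G^2<\infty$, and that
\begin{equation}\label{dn}
\cE_\pm(g,\phi)=\mp\int_{\Sigma/\Z^2}\phi\,U_h(\theta,0)\,d\theta,
\qquad\phi\in C_c^\infty(\Sigma/\Z^2).
\end{equation}
Thus $\cE(g,\phi)=0$ for these $\phi$.

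\emph{Step 4. General test functions.} By (\ref{gagl}), if $\phi_n\to\phi$ almost
everywhere and $\|\phi_n\|$ is bounded, then $\|\phi\|<\infty$ and
$\phi_n\to\phi$ weakly. In that case $\cE_\pm(g,\phi_n)\to\cE_\pm(g,\phi)$.

Let $f^\pm$ be the values of $f$ on the two sides $\pm H>0$ of $\Sigma$. The jump
$q=f^+-f^-$ is periodic and constant on each component of $\Sigma$. It is
bounded by Lemma~\ref{jumps}. By Lemma~\ref{tight}(a),
\[
\int_\Gamma\int_0^\infty\frac{|\xi_\nu(\theta+s)-\xi_\nu(\theta)|}{s^{3/2}}\,ds\,d\theta
\le C\int_0^\infty\frac{\min(s,A_\nu)}{s^{3/2}}\,ds\le CA_\nu^{1/2},
\]
and $\xi_\nu$ is nonzero on at most two contours modulo translations. Since
$0\le\psi_n\le1$ on $\Sigma$, (\ref{gagl}) shows that $\|\psi_n\|$ and
$\|q\psi_n\|$ are bounded.

We now extend the identity $\cE(g,\phi)=0$ in three stages, always assuming
$\|\phi\|<\infty$. Mollification in $\theta$ gives it for bounded $\phi$ with
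compact support in $\Sigma/\Z^2$. The approximations $\psi_n\phi$ then give it
for all bounded $\phi$, because
$\|\psi_n\phi\|\le\|\phi\|+\|\phi\|_\infty\|\psi_n\|$. Truncation gives
(\ref{limit}).

\emph{Step 5. Convergence of $\sigma$.} By the divergence theorem,
\[
T(\psi_n)=\sqrt\kappa\int_{\Sigma/\Z^2}q\psi_n\,u_h(\theta,0)\,d\theta .
\]
Test (\ref{bl}) on $\{h>0\}$ with $q\psi_n(\theta)\phi(h)$, where $\phi(0)=1$.
This expresses the last integral through quantities that converge weakly. With
(\ref{dn}) we find that $\kappa^{-1/2}T(\psi_n)\to\cE_-(g,q\psi_n)$. By
Lemma~\ref{tight}(b) and Step~4, $\kappa^{-1/2}\sigma\to\cE_-(g,q)$.

The function $f^+$ is constant on positive contours, and $f^-$ is constant on
negative ones. Hence $\|f^+\|\le\|q\|<\infty$. As $f^+-g$ is periodic,
\[
\cE_-(g,q)=\cE_-(g,f^+)=\cE(g,f^+)=\cE(g,g).
\]

\emph{Step 6. Positivity.} If $m(e)\ge2$, then $e\cdot de=0$ by
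Lemma~\ref{upper}. Let $m(e)=1$. Take a smooth loop $\gamma$ with
$e\cdot[\gamma]\ne0$ that avoids $Z_2$ and is transversal to $\Sigma$. For small
regular values $\pm t$, the part of $\gamma$ outside the discs of
Lemma~\ref{level} is not empty. It consists of short arcs, each of which crosses
$\Sigma$ once. Between two consecutive arcs, $\gamma$ enters and leaves one
maximal disc. So along a lift of $\gamma$ the two crossing points lie on a
common contour.

If $\cE(g,g)=0$, then $g$ is constant on each contour, and so takes the same
value at all these crossing points. This contradicts $e\cdot[\gamma]\ne0$.
\end{proof}

\section{The Lower Bound on the Effective Diffusivity}\label{se5}

Since $J$ is divergence free, there is a function $w$ on $\R^2$ with
\begin{equation}\label{conj}
\nabla w=H\nabla u+\kappa\nabla^\perp u .
\end{equation}
The Jacobian of the map $(u,w)$ is $\kappa|\nabla u|^2$. So the map is
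quasiregular, and it differs by a bounded function from a linear map of
determinant $\sigma>0$. By the Stoilow factorization \cite{AIM}, it is a
quasiconformal homeomorphism of the plane followed by an entire function. Being
proper and of degree one, \emph{the map $(u,w)$ is a homeomorphism of the plane}.
Conjugate functions are used in this way in \cite{AN}. If $e\in\Z^2$, then
translation by $e^\perp$ preserves $u$ and increases $w$ by $\sigma$.

We shall control $u$ and $w$ along a chain of thin boxes that follows the zero
level. A \emph{box} is the image of $(-1,1)^2$ under a map
\[
(X,Y)\mapsto\big(x_0+\ell X,\ b(x_0+\ell X)+\delta Y\big),\qquad
0<\delta\le\ell\le1,\quad|b'|\le2,
\]
or under such a map with the axes interchanged. Put $\lambda=\kappa\ell/\delta$.
We require that on the box
\begin{equation}\label{box}
|H-\lambda P|\le C\kappa,\qquad P=\sum_{j=1}^Np_j(X)Y^j,\qquad|p_j|+|p_j'|\le C,
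\end{equation}
and that either $\delta=\ell$ or $\inf|p_j|\ge c$ for some $j$.

A \emph{chain of class $\bk\in\Z^2$ and size $M\ge1$} is a sequence of boxes
$B_0,\dots,B_n=B_0+\bk$ such that $\lambda_i\asymp\lambda_{i-1}$,
$|B_{i-1}\cap B_i|\ge c\max(|B_{i-1}|,|B_i|)$, and
\begin{equation}\label{size}
\sum_i\ell_i\le M,\qquad
\sum_i\min\Big(\frac{\lambda_i}t,\frac t{\lambda_i}\Big)^{1/2}\le M
\quad\text{for all }t\ge\kappa\ln^2\kappa .
\end{equation}
The next lemma is proved in Section~\ref{se7}.

\begin{lemma}\label{chains}
(a) For every $N$, every small $\kappa$ and every $e\neq0$, there is a chain with
$e\cdot\bk\ne0$ and size $M=C\kappa^{-2/N}\ln^2\kappa$. The constants, and the
range of $\kappa$, depend only on $H$ and $N$.

(b) If $H$ is analytic and not constant, then for some $N$ one can take $M=C$.
\end{lemma}

\begin{lemma}\label{poinc}
In a box, put $F=\delta|\nabla u|$, and let $u_B$ be the mean of $u$. Then, with
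norms in $L^2(dX\,dY)$,
\[
\|u-u_B\|_2\le C\|F\|_2\le C'(\sigma/\lambda)^{1/2}.
\]
\end{lemma}

\begin{proof}
The second inequality holds because $\|F\|_2^2=E(B)/\lambda$. If $\delta=\ell$,
the first is the Poincar\'e inequality. In general, (\ref{conj}) and (\ref{box})
give
\begin{equation}\label{boxeq}
|u_Y|+|w_Y|/\lambda+|w_X/\lambda-Pu_X|\le CF .
\end{equation}
Write $u=\bar u(X)+\tilde u$ and $w=\bar w(X)+\tilde w$, where the bars denote
means in $Y$. Then $\|\tilde u\|_2+\|\tilde w\|_2/\lambda\le C\|F\|_2$.

Let $|p_j|\ge c$. Choose a polynomial $\vartheta(Y)$ with $\int\vartheta Y^j=1$
that is orthogonal to the other powers $Y^i$, $0\le i\le N$. Integrating
$w_X/\lambda-Pu_X$ against $\vartheta$, we get $p_j\bar u'=R_1'+R_2$. Here
$R_1=\int\vartheta(\tilde w/\lambda-P\tilde u)\,dY$ and
$\|R_1\|_2+\|R_2\|_2\le C\|F\|_2$. Thus
\[
(\bar u-R_1/p_j)'=R_2/p_j+R_1p_j'/p_j^2 ,
\]
and $\bar u$ is within $C\|F\|_2$ of a constant in $L^2$.
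\end{proof}

\begin{lemma}\label{lower}
Let $e\in\Z^2\setminus\{0\}$ and $m(e)=m<\infty$. Suppose that there is a chain
of size $M$ with $e\cdot\bk\ne0$, and that $M^2\sigma\ge\kappa\ln^2\kappa$. Then
$\sigma\ge cM^{-4}\eta$, where $c$ does not depend on $e$.
\end{lemma}

\begin{proof}
\emph{Step 1. A path on which $u$ changes and $w$ changes little.} By
Lemma~\ref{poinc} and Chebyshev's inequality, we can choose
$z_i\in B_{i-1}\cap B_i$ with the following property in each of the two boxes.
The quantity $|u(z_i)-u_B|$, and the integrals $\int F\,dX$ and $\int F\,dY$ along
the coordinate lines through $z_i$, are at most $C(\sigma/\lambda)^{1/2}$.

Put $z_{n+1}=z_1+\bk$. Join $z_i$ to $z_{i+1}$ in $B_i$ by a path $\pi_i$ that
follows two of these lines. Its length is at most $C\ell_i$, and
\begin{equation}\label{du}
|u(z_{i+1})-u(z_i)|\le C(\sigma/\lambda_i)^{1/2}.
\end{equation}
On a subpath of $\pi_i$ where $\osc u\le1$, use (\ref{boxeq}) and integrate
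$P\,du$ by parts. This gives
\begin{equation}\label{dw}
\osc w\le C\big(\lambda_i+(\lambda_i\sigma)^{1/2}\big).
\end{equation}

Let $t=C_1M^2\sigma$ with $C_1$ large. The total increment of $u$ along the chain
is $e\cdot\bk$, a nonzero integer. By (\ref{du}) and (\ref{size}), the boxes with
$\lambda_i>t$ contribute at most $1/2$ to it. The other boxes form at most $CM$
runs of consecutive boxes. Indeed, $\lambda_i\asymp t$ wherever a run is
interrupted, and (\ref{size}) bounds the number of such $i$.

So along some run $u$ changes by at least $\omega=c/M$, where we take $c<1$. This
run contains a path $\pi$ that crosses a band $\{u_0\le u\le u_0+\omega\}$ from
side to side without leaving it. By (\ref{dw}) and (\ref{size}),
\[
\operatorname{length}(\pi)\le CM,\qquad
\osc_\pi w\le C\sum_{\lambda_i\le t}(t\lambda_i)^{1/2}\le CM^3\sigma .
\]

\emph{Step 2. Transfer to a fixed loop.} Choose a loop $\gamma$ that avoids
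$Z_{m+1}$ and has $e\cdot[\gamma]\ne0$. Subgroups of $\Z^2$ are finitely
generated, so a finite family of loops serves for all $e$. At a point outside
$Z_{m+1}$, in all but finitely many directions, some directional derivative of
$H$ of order between $0$ and $m$ is nonzero. We may therefore take $\gamma$ to be
a polygon such that, on each side, some derivative of order at most $m$ along
that side does not vanish.

For small $s$, and uniformly over small translates of $\gamma$, this has two
consequences. The set $\gamma\cap\{|H|\le s\}$ has length at most $Cs^{1/m}$. Its
complement in $\gamma$ consists of a bounded number of arcs, on which $1/H$ has
variation at most $C/s$.

By averaging over small translations, we may further assume that
$\int_\gamma|\nabla u|^2dl\le C\sigma/\kappa$, and that $\gamma$ meets $\pi$ on
the torus at most $CM$ times, counted with multiplicity. A lift of $\gamma$
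contains an arc $\gamma'$, shorter than one period, that crosses the band
without leaving it.

In the coordinates $(u,w)$ the band is a straight strip. The translates of $\pi$
by multiples of $e^\perp$ cross this strip, and each is shifted from the previous
one by $\sigma$ in the direction of $w$. The arc $\gamma'$ meets at most $CM$ of
them. Therefore
\[
\osc_{\gamma'}w\le\osc_\pi w+CM\sigma\le CM^3\sigma .
\]

\emph{Step 3. Integration along $\gamma'$.} Where $|H|\le s$, estimate $\int|du|$
by the Cauchy--Schwarz inequality. Where $|H|>s$, write
$du=(dw-\kappa\nabla^\perp u\cdot dx)/H$ and integrate the first term by parts.
Since $\kappa\int_\gamma|\nabla u|\,dl\le C(\kappa\sigma)^{1/2}\le C\sigma$, we
obtain
\[
\frac cM=\omega\le C\Big(\frac{s^{1/m}\sigma}\kappa\Big)^{1/2}+\frac{CM^3\sigma}s .
\]
Take $s=C_2M^4\sigma$ with $C_2$ large. If this $s$ is not small, the lemma is
obvious. Otherwise $\sigma^{1+1/m}\ge c\kappa M^{-2-4/m}$, which gives
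$\sigma\ge cM^{-3}\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The upper bounds follow from Lemma~\ref{upper}. So does (b), because
$\sigma\ge\kappa|e|^2$. A nonconstant analytic function has bounded order of
vanishing on $\T^2$, so $m<\infty$ in (c).

For integer $e$, Lemmas \ref{chains}(a) and \ref{lower} give the lower bound in
(a), since $N$ is arbitrary. In particular $\sigma\ge\kappa\ln^2\kappa$ for small
$\kappa$. So Lemmas \ref{chains}(b) and \ref{lower} give the lower bound in (c).
Both bounds are uniform over the integer vectors with $m(e)=m$.

To treat real $e$, note that $\mathcal V_j=\{0\}\cup\{e:m(e)\ge j\}$ is the
annihilator of the classes of the loops avoiding $Z_j$. It is thus a rational
subspace. We have $e\in\mathcal V_m\setminus\mathcal V_{m+1}$, and there are three
cases.

If $\mathcal V_m$ is a line, then $e$ is a multiple of an integer vector.

If $\mathcal V_{m+1}$ is a line, write $e=\alpha e_1+e_0$, where $\alpha\ne0$,
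$e_1\in\Z^2\setminus\mathcal V_{m+1}$ and $e_0\in\mathcal V_{m+1}$. The function
$\sigma^{1/2}$ is a norm, and $\sigma(e_0)\le C\kappa^{(m+1)/(m+2)}$. Hence
$\sigma(e)\sim\alpha^2\sigma(e_1)$.

Finally, let $\mathcal V_m=\R^2$ and $\mathcal V_{m+1}=\{0\}$. The quadratic form
$\sigma$ is at least $cM^{-4}\eta$ on $\Z^2\setminus\{0\}$. By Minkowski's theorem
its determinant is at least $cM^{-8}\eta^2$. Its larger eigenvalue is at most
$C\eta$, so the smaller one is at least $cM^{-8}\eta$.
\end{proof}

\section{The Case of Open and Nearly Open Channels}\label{se6}

Let $\phi$ be $e$-periodic, and let $\psi$ be $te$-periodic for some $t\in\R$.
Suppose that both are Lipschitz. Then $\int\nabla^\perp u\cdot\nabla\psi=0$, so
(\ref{fluxid}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{var}
\sigma\le2\int_{\T^2}\Big(\kappa|\nabla\phi|^2+\kappa^{-1}|H\nabla\phi-\nabla\psi|^2\Big).
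\end{equation}
This is a version of the variational principle of \cite{FP}.

First let the flow have open channels. There is then an annulus of regular
stream lines of some class $\bk\ne0$. By \cite{AM}, there is a finite positive
measure $\nu$, independent of $\kappa$, such that
$\sigma=\kappa|e|^2+\kappa\int(\kappa^2+s^2)^{-1}d\nu(s)$. So as
$\kappa\downarrow0$, the product $\kappa\sigma$ converges and $\sigma/\kappa$
increases.

If $e\cdot\bk=0$, take $\phi$ to be a function of $H$ on each lift of the annulus
and locally constant elsewhere, and let $\nabla\psi=H\nabla\phi$. By (\ref{var}),
$\sigma/\kappa$ has a finite positive limit. If $e\cdot\bk\ne0$, test
(\ref{cell}) with a function $\beta(H)\ge0$ supported in the annulus. This gives
$|e\cdot\bk|\int\beta(s)\,ds\le C(\kappa\sigma)^{1/2}$, so $\kappa\sigma$ has a
positive limit. This justifies the Remark in Section~\ref{se1}.

The example for Theorem~\ref{t3} imitates a narrow open channel along a wall.
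The channel is blocked by a column of small vortices, which pass the heat from
one side to the other while hardly mixing the different stream lines.

\begin{proof}[Proof of Theorem \ref{t3}]
Write $(x,y)$ for the coordinates, and let $e=(0,1)$. Fix a smooth periodic
function $S(y)$, equal to $y^m$ for $|y|\le1/4$, whose other zeros are simple.
Consider smooth functions
\[
H=a(x)S(y)+G(x,y),\qquad a\ge0,\quad a(0)=0,\quad a(1/2)>0,\quad G(0,\cdot)\le0,
\]
where $G$ vanishes outside the rectangle $R=(-\frac14,\frac14)\times(0,\frac14)$.

The set $\{H>0\}$ misses both axes. The set $\{H<0\}$ lies in the disjoint union
of $R$ and $\{S<0,\ x\ne0\}$. So all loops in $\{H\ne0\}$ are contractible, and
the flow is cellular. The line $y=0$ lies in $Z_m$, and the line $x=1/2$ avoids
$Z_{m+1}$. Hence $m(e)=m$.

Call such an $H$ \emph{admissible} if $G$ has compact support in $R$, if $a$
vanishes exactly on an interval $[-r,r]$ with $0<r<1/4$, and if
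$|a'|\le C_\tau a^{1-\tau}$ for all $\tau\in(0,1)$. We prove the following claim.

\smallskip\noindent\emph{For each admissible $H$ and $\epsilon>0$ there are
$\kappa<\epsilon$ and an admissible $\tilde H$, with $\tilde a\ge a$ and
$(\tilde a,\tilde G)$ arbitrarily close to $(a,G)$ in $C^\infty$, for which
$\sigma<\epsilon\eta$.}

\smallskip\noindent
For fixed $\kappa$, $\sigma$ depends continuously on $H$. We may therefore apply
the claim successively with $\epsilon=1/j$, choosing the perturbations so small
that they are summable in $C^\infty$ and preserve the earlier inequalities. The
limit is the required flow.

\emph{The perturbation.} We choose $K$ large, then an integer $n>6/r$ large, and
then $\kappa$ small. Constants $C$ below do not depend on these parameters. Put
$t=K\eta$ and $A=\eta^2/\kappa$. As $\kappa\to0$ we have $t/A\to0$. Since
$m\ge2$, we also have $A\to0$. Fix $y_0\in(0,1/4)$ such that $G=0$ for
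$0\le y\le y_0$. For $1\le i\le n$ put
\[
X=nx,\qquad z=3(y/y_0)^m,\qquad z_i=1+\frac{i-1/2}n,\qquad
Y_i=n(z-z_i),\qquad t_i=tz_i .
\]
Fix a smooth $q(X)\in[0,1]$ that vanishes exactly on $[-1,1]$, equals $1$ for
$|X|\ge2$, and satisfies $|q'|\le C_\tau q^{1-\tau}$. Fix also
$b\in C_c^\infty((-6,6)\times(-\frac12,\frac12))$ such that
\begin{gather*}
b(0,\cdot)\le0,\qquad b(X,-\tfrac14)<0\le b(X,\tfrac14)\quad\text{for }|X|\le4,\\
b(X,Y)=\alpha(X)Y\quad\text{for }|X|\ge3,\ |Y|\le\tfrac14 .
\end{gather*}
Here $\alpha\ge0$, and $\alpha=1$ for $3\le|X|\le4$. For $|x|\le1/2$ and
$0\le y\le1$ define
\[
\tilde a=a+3ty_0^{-m}q(X),\qquad\tilde G=G+A\sum_ib(X,Y_i).
\]
The function $\tilde H$ is admissible, and the perturbation tends to zero in
$C^\infty$ as $\kappa\to0$. For $3\le|X|\le nr$ and $|Y_i|\le1/4$ we have
\begin{equation}\label{lin}
\tilde H=t_i+\big(t/n+A\alpha(X)\big)Y_i .
\end{equation}

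\emph{The test functions.} Let $\Phi_i^+(h)$ pass from $0$ to $1$ on the interval
$|h-t_i|\le t/(4n)$, with derivative $O(n/t)$. Let $\Phi_i^-(h)$ pass from $0$ to
$1$ on $[-t,0]$, with derivative $O(1/t)$. Choose both so that
$\int h\,d\Phi_i^\pm=t_i$; the function $\Phi_i^-$ is not monotone. Let
$\vartheta(X)$ be a cutoff equal to $1$ for $|X|\le3$ and to $0$ for $|X|\ge4$. Put
\[
\Phi_i(X,h)=\vartheta\Phi_i^-+(1-\vartheta)\Phi_i^+,\qquad
\Psi_i(X,h)=\int_{-\infty}^hs\,\partial_s\Phi_i(X,s)\,ds .
\]
Set $(\phi_i,\psi_i)=(\Phi_i,\Psi_i)(X,\tilde H)$ on the union of
$\{|x|\le r,\ |Y_i|\le\frac14\}$ and $\{|x|\ge r,\ 0\le y\le y_0\}$. In the rest
of the strip $0\le y\le1$, let this pair be $(0,0)$ below that set and $(1,t_i)$
above it. For small $\kappa$ the pair is continuous, by (\ref{lin}) and the
conditions on $b(X,\pm\frac14)$. We use (\ref{var}) with
$\phi=n^{-1}\sum\phi_i$ and $\psi=n^{-1}\sum\psi_i$, extended with periodic
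gradients. The gradients of different terms have disjoint supports.

For $|X|\le6$ we compute in the coordinates $(X,Y_i)$, which changes the
integrals by a bounded factor. In these coordinates
$\|\tilde H\|_{C^2}\le CA$. Green's formula then gives
$\int_{\{\tilde H\in I\}}|\nabla\tilde H|^2\le CA|I|$ for every interval $I$. Hence
\[
\kappa\int|\nabla\phi_i|^2\le C\kappa An/t+C\kappa=Cn\eta/K+C\kappa .
\]
The field $\tilde H\nabla\phi_i-\nabla\psi_i$ is $O(t)$. It is supported where
$3\le|X|\le4$ and $|\tilde H|\le2t$, a set of area $O(t/A)$. Its contribution is
at most $Ct^3/(\kappa A)=CK^3\eta$.

For $|X|\ge6$ we have $\tilde H\nabla\phi=\nabla\psi$. Here $\phi$ is a function
of $\tilde a(x)y^m$ whose derivative is $O(1/t)$ and is supported in $[t,2t]$.
Thus $\kappa\int\phi_y^2\le C\kappa t^{-1/m}=CK^{-1/m}\eta$. Also
$|\phi_x|\le C|a'|/\tilde a\le C_\tau t^{-\tau}$, so $\kappa\int\phi_x^2=o(\eta)$.

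Altogether
\[
\sigma\le C\eta\,\big(K^{-1/m}+K^{-1}+K^3/n\big)+o(\eta),
\]
which proves the claim.
\end{proof}

\section{Proof of the Technical Lemmas}\label{se7}

\begin{proof}[Proof of Lemma \ref{level}]
For a regular value $t$, the level curves bound finitely many discs, any two of
which are nested or disjoint. The complement $O_t$ of the closed discs is
connected and contains loops of every class. On $O_t$ the function $H-t$ has
constant sign. Let $t_*$ be the supremum of the regular $t$ for which this sign
is positive.

A loop in $\{H>t_*\}$ or in $\{H<t_*\}$ misses $O_t$ for a suitable $t$ near
$t_*$. It therefore lies in a disc and is contractible. Subtract $t_*$ from $H$.
The complement of the discs bounded by the curves $|H|=t$ is again connected and
contains loops of every class. It cannot lie in $\{|H|>t\}$, so it lies in
$\{|H|<t\}$. As $t$ can be arbitrarily small, this also shows that $t_*$ is
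unique.
\end{proof}

\begin{proof}[Proof of Lemma \ref{jumps}]
We consider only polygonal paths $\gamma$ that meet $Z_m$ a finite number
$n(\gamma)$ of times. We first show that for loops
\begin{equation}\label{loop}
|e\cdot[\gamma]|\le C\,n(\gamma).
\end{equation}
If $n(\gamma)=0$, this holds because $m\le m(e)$.

Suppose that the classes of all such loops are multiples of one primitive vector
$\bk$. Decompose $\gamma$ into simple loops and retraced segments. A simple loop
on the torus has zero or primitive class, so here its class is $0$ or $\pm\bk$.
At most $n(\gamma)$ of these loops meet $Z_m$, and the others do not contribute
to $e\cdot[\gamma]$. This gives (\ref{loop}).

Otherwise, fix two such loops with independent classes. Their lifts cut the
plane into pieces of bounded diameter. After removing $Z_m$, the two loops are
covered by finitely many arcs that avoid $Z_m$. Let $\Omega$ be a component of
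$\R^2\setminus Z_m$. Either $\Omega$ lies in one piece, or each of its points is
within a bounded distance of a lifted arc contained in $\Omega$. If two lifts of
the same arc lie in $\Omega$ and differ by $\bk$, then $\bk$ is the class of a
loop avoiding $Z_m$, so $e\cdot\bk=0$. The interval $\{e\cdot x:x\in\Omega\}$ is
therefore covered by a bounded number of intervals of bounded length. Its length
is thus bounded uniformly in $\Omega$, and (\ref{loop}) follows.

Call two points of $\T^2\setminus Z_m$ equivalent if one of our paths joins them.
Choose a base point in each class, and put
\[
\varphi(x)=\inf_\gamma\Big(C\,n(\gamma)-\int_\gamma e\cdot dx\Big),
\]
where $\gamma$ runs over the paths from the base point to $x$. The infimum is
finite by (\ref{loop}). Concatenation of paths shows that $f=\varphi+e\cdot x$
satisfies the required inequality. The case $n=0$ shows that $f$ is locally
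constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contours}]
If $p_i$ and $p_j$ border different components of $\{H>0\}$, then $p_i(t)$ and
$p_j(t)$ never share a stream line. So we may assume that all the $p_i$ border
one $\Omega$. Join them to the base point of $\Omega$ by arcs in $\Omega$ that
begin along the transversals and meet only at the base point. For small regular
$t$, these arcs, cut off at the points $p_i(t)$, lie in $\Omega_t$.

The boundary of $\Omega_t$ consists of finitely many closed stream lines, one
for each component of $\R^2\setminus\Omega_t$. This gives the last statement of
the lemma. The set $\R^2\setminus\Omega_t$ shrinks as $t\downarrow0$, so the
partition can only become finer and is eventually constant. The arcs that end on
a given stream line all lie on the side of it to which $\nabla H$ points. The
cyclic order of their ends is therefore determined by their cyclic order at the
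base point, which does not depend on $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chains}]
Consider a graph $x_2=b(x_1)$, or $x_1=b(x_2)$, over an interval of length at most
one, with $|b'|\le2$. Let $\rho(x)$ be the distance from $x$ to the ends of the
interval. Call the graph \emph{regular} if there are functions $a_1,\dots,a_N$
such that
\begin{gather*}
\Big|H(x,b(x)+z)-\sum_{j=1}^Na_j(x)z^j\Big|\le C\kappa\quad\text{for }|z|\le\kappa^{1/N},
\qquad|a_j|\le C,\qquad|a_j'|\le\frac{C|a_j|}\rho,\\
\Delta(x):=\min\Big\{\rho,\ \min_j\big(\kappa\rho/|a_j|\big)^{1/(j+1)}\Big\}\le\kappa^{1/N}.
\end{gather*}
On a regular graph, take the points $x_n$ at which
$\rho=(3/4)^n\max\rho\ge\kappa$, on both sides of the midpoint. Place a box at
each of them, with $\ell=\rho(x_n)/2$ and $\delta=\Delta(x_n)/2$. Then
\begin{equation}\label{lam}
\lambda=\max(\kappa,\Lambda_n),\qquad
\Lambda_n=\max_j\big(|a_j(x_n)|\,\kappa^j\rho(x_n)^j\big)^{1/(j+1)} .
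\end{equation}
On the box, each $|a_j|$ varies by at most a bounded factor. So (\ref{box})
holds with $p_j=a_j\delta^j/\lambda$. Either $\delta=\ell$, or $|p_j|\ge c$ for
the index $j$ that realizes $\Delta(x_n)$. Consecutive boxes have comparable
dimensions and overlap as required.

At each end of the graph add a square of side $20\kappa$. There $|H|\le C\kappa$,
so the square is a box with $P=0$. It contains the nearest box on the graph, for
which $\delta\asymp\ell\asymp\kappa$. If the graph is too short to carry any
boxes, the two squares overlap as required. Thus a loop made of regular graphs
gives a chain of the same class, with $O(|\ln\kappa|)$ boxes for each graph.

\smallskip
(a) We approximate $H$ by polynomials, following an idea of Yomdin \cite{Yo},
and use the following standard facts \cite{BPR}. A semialgebraic set of bounded
complexity has a bounded number of components. Two points of a component can be
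joined within it by a semialgebraic path of bounded complexity. A semialgebraic
function of one variable of bounded complexity is smooth and monotone on each of
a bounded number of intervals, and its derivative has bounded complexity.

Divide the torus into closed squares $Q$ with side between $\kappa^{1/N}/2$ and
$\kappa^{1/N}$. Let $P_Q$ be the Taylor polynomial of $H$ of degree $N$ at the
center of $Q$. For small $\kappa$ we have $|H-P_Q|\le\kappa$ within distance
$\kappa^{1/N}$ of $Q$. The components of the sets $Q\cap\{|P_Q|\le2\kappa\}$ are
compact, their total number is $O(\kappa^{-2/N})$, and they cover
$\{|H|<\kappa\}$.

By Lemma~\ref{level}, the intersection graph of these components has closed
walks of every class. It therefore has a simple cycle with $e\cdot\bk\ne0$.
Choose a point in the intersection of each two consecutive components of the
cycle. Within each component, join the two chosen points by a path of bounded
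complexity.

Split each path into a bounded number of graphs with $|b'|\le1$, on which the
functions $a_j=\partial_2^jP_Q(x,b(x))/j!$ and their derivatives are monotone and
do not change sign. Split further where some $|a_j|$ crosses one of the values
$2^i\kappa$, $i\ge0$. On a piece where $|a_j|\le\kappa$, replace $a_j$ by zero. On
the other pieces, monotonicity of $a_j'$ gives
$\rho|a_j'|\le\sup|a_j|\le2|a_j|$.

We obtain $O(\kappa^{-2/N}|\ln\kappa|)$ regular graphs, and hence a chain of
$O(\kappa^{-2/N}\ln^2\kappa)$ boxes. Each term of the sums in (\ref{size}) is at
most one, so (a) follows.

\smallskip
(b) The zero set of $H$ is now a finite graph, and a deformation retract of one
of its neighborhoods. By Lemma~\ref{level} it contains loops of classes $(1,0)$
and $(0,1)$. By Puiseux's theorem these loops consist of finitely many analytic
graphs with $|b'|\le2$, such that near each end $b$ is a convergent series in a
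fractional power of $\rho$. The same is true of the functions
$a_j=\partial_2^jH(x,b(x))/j!$. If $a_j\not\equiv0$, it has finitely many zeros.
After subdividing at them, we have $|a_j'|\le C|a_j|/\rho$, and on each half of
each graph $|a_j|\asymp\rho^q$ for some $q\ge0$.

Since $H\not\equiv0$, on each graph some $a_k$ is not identically zero. After the
subdivision, $|a_k|\ge c\rho^q$ with some $q\ge1$. If $N\ge k$, then
\[
\Delta^{k+1}\le C\kappa\rho^{1-q}\le C\kappa\Delta^{1-q},
\]
so $\Delta\le C\kappa^{1/(k+q)}$. Take $N$ larger than all the numbers $k+q$, and
subdivide at the zeros of the other nontrivial $a_j$, $j\le N$. This can only
decrease $\Delta$. For small $\kappa$ the graphs are then regular, by Taylor's
formula.

The number of graphs does not depend on $\kappa$, so $\sum\ell_i\le C$. By
(\ref{lam}), on each half of a graph $\Lambda_{n+s}\le C(3/4)^{s/2}\Lambda_n$.
Hence the boxes with $\lambda>\kappa$ make a bounded contribution to the second
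sum in (\ref{size}). There are $O(|\ln\kappa|)$ boxes with $\lambda=\kappa$, and
each contributes at most $1/|\ln\kappa|$. This proves (b).
\end{proof}

\end{document}
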